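# Sublinear separators and expansion: the exact bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $0<\varepsilon<1/2$. We prove that every hereditary graph class with balanced separators of order $\Theta(n^{1-\varepsilon})$ has expansion $\Omega\big((r/\log r)^{\frac1{2\varepsilon}-1}\big)$ and $O\big(r^{\frac1\varepsilon-1}\big)$, and that both bounds are attained up to constant factors. This determines the exponent left open by Dvořák and removes all logarithmic uncertainty. The lower bound comes from a new separator theorem: an $n$-vertex graph with no $r$-shallow $K_h$ minor has a balanced separator of order $O(h\sqrt n+n\log n/r)$. This theorem is optimal in all three parameters. It strengthens both the Plotkin–Rao–Smith theorem and the recently proved Alon–Seymour–Thomas conjecture.

## 1. Introduction

Graphs are finite and simple, and logarithms are natural. We write $|G|$ and $e(G)$ for the numbers of vertices and edges of $G$. The *density* of $G$ is $e(G)/|G|$.

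A set $S\subseteq V(G)$ is a *balanced separator* if every component of $G-S$ has at most $2|G|/3$ vertices. Let $s(G)$ be the least size of such a set. An *$r$-shallow minor* of $G$ is obtained from a subgraph of $G$ by contracting disjoint subgraphs of radius at most $r$, called *branch sets*. Let $\nabla_r(G)$ be the maximum density of an $r$-shallow minor of $G$. For a class $\mathcal G$, put
$$s_{\mathcal G}(n)=\max\{s(G):G\in\mathcal G,\ |G|\le n\},\qquad \nabla_{\mathcal G}(r)=\sup_{G\in\mathcal G}\nabla_r(G).$$
A class is *hereditary* if it is closed under induced subgraphs.

### Previous results

Dvořák and Norin [6] proved that a hereditary class has strongly sublinear separators if and only if $\nabla_{\mathcal G}$ is polynomially bounded. Esperet and Raymond [8] asked for the optimal exponents. To my knowledge, the best bounds are those of Dvořák [5], building on [8, 15]. If $\mathcal G$ is hereditary and $s_{\mathcal G}(n)=\Theta(n^{1-\varepsilon})$, then
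$$\nabla_{\mathcal G}(r)=\Omega\big(r^{\frac1{2\varepsilon}-1}/\operatorname{polylog}r\big)\quad\text{and}\quad \nabla_{\mathcal G}(r)=O\big(r^{\frac1\varepsilon-1}\operatorname{polylog}r\big).$$
Dvořák showed that the exponent $\frac1\varepsilon-1$ is optimal.

Let $b_\varepsilon$ be the supremum of the numbers $b$ such that all these classes satisfy $\nabla_{\mathcal G}(r)=\Omega(r^b)$. Define $b'_\varepsilon$ in the same way, assuming only $s_{\mathcal G}(n)=\Omega(n^{1-\varepsilon})$. Dvořák proved that both vanish for $\varepsilon\ge1/2$, and that
$$\frac1{2\varepsilon}-1\le b'_\varepsilon\le b_\varepsilon\le\frac1{2\varepsilon}-\frac12\qquad(0<\varepsilon<1/2).$$
He left open the value of $b_\varepsilon$, its continuity at $1/2$, and whether $b'_\varepsilon=b_\varepsilon$.

For an $n$-vertex graph $G$ with no $r$-shallow $K_h$ minor, Plotkin, Rao and Smith [15] proved
$$s(G)=O(h^2r+n\log n/r).\tag{1}$$
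For graphs with no $K_h$ minor at all, Conroy, Le and Spalding-Jamieson [3] and, independently, Lin [11] recently proved $s(G)=O(h\sqrt n)$, as conjectured by Alon, Seymour and Thomas [1]. Their arguments do not control the radii of the branch sets. The authors of [3] ask whether their method can improve separators in more general settings, including polynomial expansion.

### New results

**Theorem 1.** Let $0<\varepsilon<1$ and $b=\max\{\frac1{2\varepsilon}-1,0\}$.

* **(a)** If $s_{\mathcal G}(n)=\Omega(n^{1-\varepsilon})$, then $\nabla_{\mathcal G}(r)=\Omega((r/\log r)^b)$.
* **(b)** If $\mathcal G$ is hereditary and $s_{\mathcal G}(n)=O(n^{1-\varepsilon})$, then $\nabla_{\mathcal G}(r)=O(r^{\frac1\varepsilon-1})$.
* **(c)** Let $g:\mathbb N\to[1,\infty)$ be non-decreasing with $g(2r)=O(g(r))$. Suppose that $g(r)=\Omega((r/\log r)^b)$ and $g(r)=O(r^{\frac1\varepsilon-1})$. Then some subgraph-closed class $\mathcal G$ has $s_{\mathcal G}(n)=\Theta(n^{1-\varepsilon})$ and $\nabla_{\mathcal G}(r)=\Theta(g(r))$.

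By (c), both (a) and (b) are tight up to constant factors. In particular,
$$b_\varepsilon=b'_\varepsilon=\max\Big\{\frac1{2\varepsilon}-1,\,0\Big\},$$
which settles all three questions from [5]. Part (a) follows from the next theorem.

**Theorem 2.** Let $n\ge2$ and $h,r\ge1$ be integers. Every graph $G$ with at most $n$ vertices and no $r$-shallow $K_h$ minor satisfies
$$s(G)=O\Big(\min\Big\{n,\ h\sqrt n+\frac{n\log n}{r}\Big\}\Big).$$
For all $n\ge2$, $h\ge5$ and $r\ge1$, some such graph attains this bound up to a constant factor. All constants are absolute.

Theorem 2 implies (1), since $2h\sqrt n\le h^2r+n/r$. Taking $r=n$ gives the theorem of [3, 11]. We also obtain the optimal separator bound for polynomial expansion, answering the question of [3] in that setting.

**Corollary 3.** Let $\beta>0$. If $\nabla_{\mathcal G}(r)=O(r^\beta)$, then
$$s_{\mathcal G}(n)=O\big(n^{1-\frac1{2\beta+2}}(\log n)^{\frac\beta{\beta+1}}\big).$$
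Some subgraph-closed class with $\nabla_{\mathcal G}(r)=O(r^\beta)$ attains this bound up to a constant factor.

## 2. Tools

For $S\subseteq V(G)$, let $N(S)=N_G(S)$ be the set of vertices outside $S$ with a neighbour in $S$. For $\alpha>0$, the graph $G$ is an *$\alpha$-expander* if $|N(S)|\ge\alpha|S|$ whenever $|S|\le|G|/2$. We use two elementary facts.

**(E1)** For $L\ge1$, a $1/L$-expander with at most $n$ vertices has diameter at most $2\lceil L\log_2n\rceil$. Indeed, balls grow by a factor of at least $1+1/L\ge2^{1/L}$ per step until they contain more than half the vertices.

**(E2)** For every $\alpha>0$ there is $\delta>0$ such that deleting at most $\delta m$ vertices from an $m$-vertex $\alpha$-expander leaves a component with at least $0.95m$ vertices. Indeed, take $\delta<\min\{0.01,0.04\alpha\}$. If there were no such component, some union of components would have size between $0.04m$ and $m/2$, contradicting expansion.

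We also use the following known results.

**(T1)** If $s(H)\le k$ for every induced subgraph $H$ of $G$, then the treewidth of $G$ satisfies $\operatorname{tw}(G)\le15k$ [7]. Conversely, it is standard that $V(G)$ has a partition $(A,S,B)$ with $|S|\le\operatorname{tw}(G)+1$, with $|A|,|B|\le2|G|/3$, and with no edge between $A$ and $B$.

**(T2)** Planar $n$-vertex graphs have $s(G)=O(\sqrt n)$, and square grids attain this order [13].

**(T3)** There is $\alpha>0$ with the following two properties. For every large even $m$ there is a cubic $\alpha$-expander on $m$ vertices [2]. For every large $x$ there is a $6$-regular $\alpha$-expander with between $\alpha x$ and $x$ vertices and girth at least $\alpha\log x$ [14].

The last tool is the key lemma of [3, 11]. Their proof is reproduced in the appendix.

**Lemma 4 (Conroy–Le–Spalding-Jamieson; Lin).** Let $H$ be a $1/L$-expander, where $L\ge1$. Let $A_1,\dots,A_p\subseteq V(H)$, not necessarily distinct, each have size at least $|H|/p$. Then some walk of length $O(pL)$ in $H$ meets every $A_i$.

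## 3. The separator theorem

**Proposition 5.** There are absolute constants $c,C_0>0$ such that the following holds for all positive integers $\ell,h$. If $G$ is an $n$-vertex $1/\ell$-expander and $h\le c\sqrt n/\ell$, then $G$ has a $K_h$ minor whose branch sets have radius at most $C_0\ell\log n$.

The proofs in [3, 11] enlarge a branch set whenever its neighbourhood becomes small, which can happen many times. We instead build shallow trees in advance, in such a way that many of them keep large neighbourhoods throughout.

In Sections 3.1 and 3.2, $G$ is an $n$-vertex $1/\ell$-expander. Call $U\subseteq V(G)$ *large* if $|U|\ge n/10$. We have
$$U\text{ large and }|N(U)|\le\frac n{20\ell}\quad\Longrightarrow\quad n-|U|\le2\ell|N(U)|\le\frac n{10}.\tag{2}$$
Indeed, expansion forces $|U|>n/2$. The set $R=V(G)\setminus(U\cup N(U))$ then has size less than $n/2$ and satisfies $N(R)\subseteq N(U)$. Hence $|R|\le\ell|N(U)|$.

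Call a large set $U$ *tight* if $|N(U')|>|N(U)|$ for every large proper subset $U'$ of $U$. The set $V(G)$ is tight, because $G$ is connected.

### 3.1 Shallow trees attached to a tight set

The construction below adapts the mesh construction of Diestel, Jensen, Gorbunov and Thomassen [4]. The new point is the bound on the depth.

**Lemma 6.** Let $q,w$ be positive integers with $k:=qw\le n/(20\ell)$. There is a tight set $U$ with $|N(U)|=k$ such that $G-U$ contains at least $q/2$ disjoint trees, each of radius at most $40\ell\log n$ and each containing at least $w/2$ vertices of $N(U)$.

*Proof.* We construct tight sets $V(G)=U_0\supset U_1\supset\dots\supset U_k$ such that $X_j:=N(U_j)$ has size $j$. We also construct rooted forests $F_j\subseteq G-U_j$ with $X_j\subseteq V(F_j)$, starting with the empty forest. Call the vertices of $X_j$ the *terminals* of $F_j$.

*Adding a terminal.* Let $j<k$. If $j<q$, choose any $v\in U_j$ and make it the root of a new tree, numbered $j+1$. If $j\ge q$, consider the tree whose number is congruent to $j+1$ modulo $q$. Choose a terminal $x$ of minimum depth in it, choose a neighbour $v\in U_j$ of $x$, and add $v$ as a child of $x$.

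By (2) and $n\ge20$, the set $U_j\setminus\{v\}$ is large. Its neighbourhood is contained in $X_j\cup\{v\}$. Let $U_{j+1}$ be an inclusion-minimal large subset of $U_j\setminus\{v\}$ with $|N(U_{j+1})|\le j+1$. Tightness of $U_j$ gives $|X_{j+1}|=j+1$, and minimality shows that $U_{j+1}$ is tight.

*Moving the terminals.* We claim that
$$J=G[(U_j\cup X_j)\setminus U_{j+1}]$$
contains $j+1$ disjoint, possibly trivial, paths from $X_j\cup\{v\}$ to $X_{j+1}$.

Otherwise, by Menger's theorem, some $Z\subseteq V(J)$ with $|Z|\le j$ meets all such paths. Let $U'$ be the set of vertices reachable from $U_{j+1}$ in $G-Z$. A shortest path in $G-Z$ from $U_{j+1}$ to $X_j\cup\{v\}$, with its first vertex removed, would be a path in $J-Z$ from $X_{j+1}$ to $X_j\cup\{v\}$. So no such path exists, and $U'\subseteq U_j\setminus\{v\}$. But $U'$ is large and $N(U')\subseteq Z$, contradicting tightness of $U_j$. This proves the claim.

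Every vertex of $X_j\cup\{v\}$ starts one of the paths, so all their other vertices lie in $U_j\setminus(U_{j+1}\cup\{v\})$. Adding the paths therefore gives a rooted forest $F_{j+1}\subseteq G-U_{j+1}$ containing $X_{j+1}$. The tree containing $v$ gains one terminal, and the other trees keep their numbers of terminals. In particular, each of the $q$ trees of $F_k$ has $w$ terminals.

*Bounding the depth.* Put $a_j=n-|U_j|$, so that $a_j\le2\ell j$ by (2). For $j\ge q$, let $\Phi_j$ be the sum, over the trees of $F_j$, of the mean depth of the terminals of that tree. Then $\Phi_q\le|F_q|\le a_q\le2\ell q$.

Consider the step from $j\ge q$ to $j+1$. The depth of $v$ exceeds the previous mean in its tree by at most $1$. The paths have total length at most $a_{j+1}-a_j-1$. Each tree ends the step with at least $\lfloor(j+1)/q\rfloor\ge(j+1)/(2q)$ terminals. Hence
$$\Phi_{j+1}-\Phi_j\le2q\,\frac{a_{j+1}-a_j}{j+1}.$$
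Summation by parts gives
$$\sum_{j=q}^{k-1}\frac{a_{j+1}-a_j}{j+1}\le\frac{a_k}k+\sum_{j=q+1}^{k-1}\frac{a_j}{j(j+1)}\le2\ell(1+\log k).$$
Thus $\Phi_k\le q\ell(6+4\log k)\le10q\ell\log n$.

It follows that at least $q/2$ trees have mean terminal depth at most $20\ell\log n$. In each of them, at least $w/2$ terminals have depth at most $40\ell\log n$. Truncate these trees at that depth and take $U=U_k$. ∎

### 3.2 Proof of Proposition 5

Put $w=\lfloor n/(160h\ell)\rfloor$ and $k=4hw$. We have $n/(h\ell)\ge c^{-2}$, so for small $c$,
$$w\ge\frac n{320h\ell},\qquad\frac n{80\ell}\le k\le\frac n{40\ell}.$$
Apply Lemma 6 with $q=4h$. We obtain a tight set $U$, with $X=N(U)$ of size $k$, and disjoint trees $C_1,\dots,C_{2h}$ in $G-U$ of radius at most $40\ell\log n$. Each set $Y_i=V(C_i)\cap X$ has size at least $w/2$.

For $W\subseteq U$, let $B_i(W)$ be the set of vertices of $W$ at distance at most $\ell$ from $Y_i$ in $G[W\cup Y_i]$. Call $i$ *alive in $W$* if $|B_i(W)|\ge w\ell/4$. An index that is alive in a subset of $W$ is also alive in $W$. Put $L=10^4\ell$ and $D=2\lceil L\log_2n\rceil$.

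**Claim 1.** There is an absolute constant $M$, independent of $c$, with the following property. If $\emptyset\ne W\subseteq U$ and $G[W]$ is a $1/L$-expander, then $G[W]$ has a subgraph $T$ of radius at most $2D$, with $|T|\le Mh\ell$, that contains a neighbour of $Y_i$ for every $i$ alive in $W$.

*Proof.* We may assume that some index is alive. For each alive $i$ we have $|B_i(W)|\ge n/(1280h)$. Apply Lemma 4 to these sets, repeated so that $p=1280h$. This gives a walk of length $O(h\ell)$ meeting all of them. For each alive $i$, insert a detour of length at most $2\ell$ in $G[W]$ that visits a neighbour of $Y_i$. The resulting walk $z_0z_1\dots z_a$ has length $a=O(h\ell)$.

Now use the shortcutting idea behind shallow-light trees [10]. Add shortest paths in $G[W]$ from $z_0$ to each of $z_D,z_{2D},\dots,z_{\lfloor a/D\rfloor D}$. By (E1), each has length at most $D$, so at most $a$ vertices are added. In the union of the walk and these paths, every vertex is within distance $2D$ of $z_0$. ∎

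**Claim 2.** Suppose that $W\subseteq U$, $|W|\ge0.9n$, and $N(W)\subseteq X\cup Z$ with $|Z|\le k/50$. Then more than $h$ indices are alive in $W$.

*Proof.* Otherwise, take a set $I$ of $h$ indices that are not alive. Put $Y=\bigcup_{i\in I}Y_i$, so $|Y|\ge hw/2=k/8$. Let $\Lambda_t$ be the set of vertices at distance exactly $t$ from $Y$ in $G[W\cup Y]$. Then
$$\sum_{t=1}^{\ell}|\Lambda_t|\le\sum_{i\in I}|B_i(W)|<\frac{k\ell}{16}\le\frac n{640}.$$
Choose $t\in\{1,\dots,\ell\}$ with $|\Lambda_t|<k/16$. The set $W'=W\setminus(\Lambda_1\cup\dots\cup\Lambda_t)$ is a large subset of $U$, and
$$N(W')\subseteq(X\setminus Y)\cup Z\cup\Lambda_t.$$
So $|N(W')|\le k-k/8+k/50+k/16<k$, contradicting tightness of $U$. ∎

Start with $W=U$ and $Z=\emptyset$. Perform the following operations until the second has been performed $h$ times.

1. If $G[W]$ is not a $1/L$-expander, choose $S\subseteq W$ with $|S|\le|W|/2$ and $|N_{G[W]}(S)|<|S|/L$. Add $N_{G[W]}(S)$ to $Z$, and remove $S\cup N_{G[W]}(S)$ from $W$.
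2. Otherwise, on the $t$-th such occasion, choose an index $i_t\notin\{i_1,\dots,i_{t-1}\}$ that is alive in $W$. Take a subgraph $T_t$ as in Claim 1, and move its vertices from $W$ to $Z$.

Both operations preserve $N(W)\subseteq X\cup Z$. The sets $S$ are disjoint, so at all times
$$|Z|\le\frac nL+Mh^2\ell\le(10^{-4}+Mc^2)\frac n\ell\le\frac k{50},$$
provided $c$ is small enough. In particular, $|N(W)|\le2k\le n/(20\ell)$.

Initially $|W|\ge0.9n$ by (2). If this holds before an operation, then afterwards $|W|\ge0.45n-|Z|\ge n/10$, and (2) again gives $|W|\ge0.9n$. So Claim 2 always applies, and the index $i_t$ can always be chosen. Each operation shrinks $W$, so the process terminates, having produced $T_1,\dots,T_h$.

The sets $V(C_{i_t})\cup V(T_t)$, for $1\le t\le h$, are disjoint. If $t\le t'$, then $i_{t'}$ was alive when $T_t$ was chosen, so there is an edge between $T_t$ and $C_{i_{t'}}$. Hence these $h$ sets are connected and pairwise adjacent. Each induces a subgraph of radius at most $40\ell\log n+1+4D=O(\ell\log n)$. ∎

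### 3.3 Proof of the upper bound in Theorem 2

The bound is increasing in $n$ and trivial for one-vertex graphs, so assume $|G|=n$. Put
$$x=\min\Big\{\frac{c\sqrt{2n/3}}h,\ \frac r{C_0\log n}\Big\}.$$
Since $s(G)\le n$, it suffices to prove $s(G)\le2n/x$, and we may assume $x\ge1$. Let $\ell=\lfloor x\rfloor$. By Proposition 5, no induced subgraph of $G$ with more than $2n/3$ vertices is a $1/\ell$-expander.

Start with $H=G$. While $|H|>2n/3$, choose $S\subseteq V(H)$ with $|S|\le|H|/2$ and $|N_H(S)|<|S|/\ell$, and delete $S\cup N_H(S)$ from $H$. Let $Z$ be the union of the sets $N_H(S)$. Every component of $G-Z$ lies in one of the sets $S$ or in the final graph $H$. So $Z$ is a balanced separator, and $|Z|\le n/\ell\le2n/x$. ∎

## 4. Expanders made of grids

The examples in [5] replace the edges of an expander by paths. We replace both vertices and edges by grids. Refined graphs on surfaces are the classical source of large separators in bounded genus (compare [9]). Here we also need to control all subgraphs and all shallow minors.

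Let $m$ be a large even integer, let $\Gamma$ be a cubic $\alpha$-expander on $m$ vertices from (T3), and let $\ell\ge1$. For each $x\in V(\Gamma)\cup E(\Gamma)$, take a disjoint copy $Q_x$ of the $\ell\times\ell$ grid, called a *tile*.

For each edge $e=uv$ of $\Gamma$, join the first row of $Q_e$ to a side of $Q_u$, and the last row of $Q_e$ to a side of $Q_v$. Each join is a perfect matching that respects the order along the two paths. Use three different sides of $Q_u$ for the three edges at $u$. The resulting graph $G_{m,\ell}$ has $\frac52m\ell^2$ vertices and maximum degree at most $4$.

**Lemma 7.** The following hold with absolute constants.

1. Every $t$-vertex subgraph $F$ of $G_{m,\ell}$ has $s(F)\le t/\ell+O(\sqrt t)$.
2. $s(G_{m,\ell})=\Omega(m\ell)$.
3. Every minor of $G_{m,\ell}$ has density at most $10\sqrt m$.
4. $\nabla_r(G_{m,\ell})\le\exp(C_1(1+r/\ell))$ for all $r$.

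*Proof.* **Part 1.** In each edge tile, choose a row containing the fewest vertices of $F$. Together these rows contain at most $t/\ell$ vertices of $F$. After they are deleted from $G_{m,\ell}$, each component consists of a vertex tile with rectangular grids attached along up to three sides. Such a component is planar, so (T2) applies to what remains of $F$.

**Part 2.** Let $|S|\le\delta m\ell/20$, with $\delta$ as in (E2). Call $u\in V(\Gamma)$ *good* if $Q_u$ and its three adjacent edge tiles together contain fewer than $\ell/10$ vertices of $S$. Each tile is counted for at most two vertices, so at most $\delta m$ vertices are not good. By (E2), some connected induced subgraph $\Gamma_0$ of $\Gamma$ has at least $0.95m$ vertices, all good. It has at least $1.5m-0.15m=1.35m$ edges.

For good $u$, the rows and columns of $Q_u$ that avoid $S$ all lie in one component $K_u$ of $G_{m,\ell}-S$. They cover at least $0.9\ell^2$ vertices.

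Let $e=uv$ be an edge of $\Gamma_0$. The columns of $Q_e$ extend to $\ell$ disjoint paths, each containing a full row or column of $Q_u$ and of $Q_v$. More than $0.8\ell$ of these paths avoid $S$. Thus $K_u=K_v$, and this component contains at least $0.8\ell^2$ vertices of $Q_e$.

Consequently, one component of $G_{m,\ell}-S$ has at least $0.8\cdot2.3\,m\ell^2>\frac23|G_{m,\ell}|$ vertices. So $S$ is not a balanced separator.

**Part 3.** Consider the subgraph induced by any $t\ge1$ tiles. There are at most $3t/2$ matchings between them. Draw the tiles in disjoint discs on the sphere, and route each matching through its own handle, twisted if necessary. This embeds the subgraph in a surface of Euler genus at most $3t$. By Euler's formula, a minor with $a$ vertices has at most $3a+9t$ edges. Its density is therefore at most
$$\min\{a/2,\ 3+9t/a\}\le3+\sqrt{9t/2}\le6\sqrt t.\tag{3}$$
Taking $t=5m/2$ proves Part 3.

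**Part 4.** Let $\Gamma'$ be the adjacency graph of the tiles, that is, $\Gamma$ with every edge subdivided once. A path passing from one vertex tile to another must cross all $\ell$ rows of an edge tile. So two vertices at distance at most $3r+1$ in $G_{m,\ell}$ lie in tiles at distance at most
$$R=2\lceil(3r+1)/\ell\rceil+2$$
in $\Gamma'$. A ball of radius $R$ in $\Gamma'$ has at most $t=3^{R+1}$ vertices.

Let $H$ be an $r$-shallow minor of $G_{m,\ell}$. For $x\in V(\Gamma')$, let $H_x$ be the subgraph of $H$ induced by the branch sets lying entirely in tiles within distance $R$ of $x$. By (3), $e(H_x)\le6\sqrt t\,|H_x|$.

Two adjacent branch sets lie within distance $3r+1$ of the centre of either one. So every edge of $H$ belongs to some $H_x$. Every vertex of $H$ belongs to at most $t$ of the graphs $H_x$. Hence $e(H)\le6t^{3/2}|H|$, as required. ∎

**Proof of the lower bound in Theorem 2.** Since $h\ge5$, planar grids give examples with $s=\Omega(\sqrt n)$. In particular, we may assume that $n$ is large. It suffices to attain $\min\{n,h\sqrt n\}$ and $\min\{n,n\log n/r\}$ separately.

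For the first quantity we may assume $h\le\sqrt n$. Because of the grids, we may also assume that $h$ exceeds a large constant. Take $m=2\lfloor h^2/2000\rfloor$ and $\ell=\lfloor\sqrt n/h\rfloor$. Then $|G_{m,\ell}|\le n$ and $10\sqrt m<(h-1)/2$. By Lemma 7, $G_{m,\ell}$ has no $K_h$ minor, and $s(G_{m,\ell})=\Omega(h\sqrt n)$.

For the second quantity, put $\ell=\lceil Kr/\log n\rceil$ for a large absolute constant $K$. We need an example with $s=\Omega(n/\ell)$. Grids suffice if $\ell\ge\sqrt n$. Otherwise, take the $6$-regular expander from (T3) with $x=n/(4\ell)$, and subdivide each edge $\ell$ times.

This graph has at most $n$ vertices and girth $\Omega(\ell\log n)$, which exceeds $6r+3$ if $K$ is large. So it has no $r$-shallow $K_3$ minor. By (E2) and (T1), the expander, and hence its subdivision, has treewidth $\Omega(n/\ell)$. By (T1), some induced subgraph of the subdivision has $s=\Omega(n/\ell)$. ∎

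## 5. Proof of Theorem 1(b)

We use a density recursion in the style of Lipton, Rose and Tarjan [12], with separators taken in a random sparse subgraph.

Fix $r\ge1$ and put $D=r^{1/\varepsilon-1}$. Let $\mathcal H$ be the class of $r$-shallow minors of graphs in $\mathcal G$. It is closed under subgraphs. Let $\rho(x)$ be the maximum density of a graph in $\mathcal H$ with at most $x$ vertices. All constants below are independent of $r$.

Let $H\in\mathcal H$ have $n\ge D$ vertices and at least one edge, and put $u=(D/n)^{\varepsilon/2}\le1$. Sample $\lceil2n/u\rceil$ edges of $H$ uniformly and independently. If two disjoint vertex sets have at least $u\,e(H)$ edges between them, the sample misses all these edges with probability at most $e^{-2n}$. There are at most $3^n<e^{2n}$ pairs of disjoint sets. So $H$ has a spanning subgraph $F$, with at most $3n/u$ edges, that contains an edge between every such pair.

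The graph $F$ is an $r$-shallow minor of some $G\in\mathcal G$. Keep only the centre of each branch set and, for each edge of $F$, two paths of length at most $r$ joining the ends of the corresponding edge of $G$ to their centres. This shows that $F$ is a minor of an induced subgraph of $G$ with at most $n+2r\,e(F)\le7rn/u$ vertices. Since $\mathcal G$ is hereditary, (T1) gives $\operatorname{tw}(F)=O((rn/u)^{1-\varepsilon})$.

Hence $V(H)$ has a partition $(A,S,B)$ with $|A|,|B|\le2n/3$, with no edge of $F$ between $A$ and $B$, and with
$$|S|\le C(rn/u)^{1-\varepsilon}=Cn\,(D/n)^{\varepsilon}u^{\varepsilon-1}\le Cun$$
for a constant $C\ge1$. By the choice of $F$, fewer than $u\,e(H)$ edges of $H$ join $A$ to $B$.

Let $K=(12C)^{2/\varepsilon}$ and suppose $n\ge KD$. Then $Cu\le1/12$, so $A\cup S$ and $B\cup S$ each have at most $3n/4$ vertices. Therefore
$$e(H)\le\rho(3n/4)\,(n+|S|)+u\,e(H),$$
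which gives
$$\frac{e(H)}n\le\frac{1+Cu}{1-u}\,\rho(3n/4)\le e^{(C+2)u}\rho(3n/4).$$

Put $x_j=(4/3)^jKD$. Applying the last inequality to graphs with $x_j<n\le x_{j+1}$ yields
$$\rho(x_{j+1})\le\rho(x_j)\exp\big((C+2)(3/4)^{j\varepsilon/2}\big).$$
The exponents form a convergent geometric series, and $\rho(x_0)\le x_0=KD$. Thus $\nabla_{\mathcal G}(r)=\sup_j\rho(x_j)=O(D)$. ∎

## 6. The remaining proofs

**Proof of Theorem 1(a).** If $\varepsilon\ge1/2$, the claim is trivial, since $\mathcal G$ contains a graph with an edge. Let $\varepsilon<1/2$. We may assume that $\nabla_{\mathcal G}(r)$ is finite. The clique $K_h$ has density $(h-1)/2$. So Theorem 2 with $h=\lfloor2\nabla_{\mathcal G}(r)\rfloor+2$ gives, for an absolute constant $C$,
$$s_{\mathcal G}(n)\le C\Big((\nabla_{\mathcal G}(r)+1)\sqrt n+\frac{n\log n}r\Big).\tag{4}$$

Suppose $s_{\mathcal G}(n)\ge an^{1-\varepsilon}$ for all large $n$, where $a>0$. For large $r$, take
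$$n=\lfloor(\gamma r/\log r)^{1/\varepsilon}\rfloor,\qquad\gamma=\min\{1,\ a\varepsilon/(2C)\}.$$
Then $\log n\le\varepsilon^{-1}\log r$, so $Cn\log n/r\le\frac a2n^{1-\varepsilon}$. Now (4) gives
$$\nabla_{\mathcal G}(r)+1\ge\frac a{2C}\,n^{1/2-\varepsilon}=\Omega\big((r/\log r)^b\big).\qquad∎$$

**Proof of Theorem 1(c).** We first find a subgraph-closed class $\mathcal G_0$ with
$$s_{\mathcal G_0}(n)=\Theta(n^{1-\varepsilon})\quad\text{and}\quad\nabla_{\mathcal G_0}(r)=O((r/\log r)^b).$$
For $\varepsilon\ge1/2$, Dvořák [5] constructed a hereditary class of planar graphs with separators of order $\Theta(n^{1-\varepsilon})$. Its closure under subgraphs will do.

For $\varepsilon<1/2$, put $m_\ell=2\lceil\ell^{2b}\rceil$. Let $\mathcal G_0$ consist of all subgraphs of the graphs $G_\ell=G_{m_\ell,\ell}$, for all large $\ell$. Then $|G_\ell|=\Theta(\ell^{2b+2})=\Theta(\ell^{1/\varepsilon})$.

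If $F\subseteq G_\ell$ has $t$ vertices, then $\ell=\Omega(t^\varepsilon)$, so Lemma 7(1) gives $s(F)=O(t^{1-\varepsilon})$. Lemma 7(2) gives
$$s(G_\ell)=\Omega(|G_\ell|/\ell)=\Omega(|G_\ell|^{1-\varepsilon}).$$
The ratios $|G_{\ell+1}|/|G_\ell|$ are bounded, so $s_{\mathcal G_0}(n)=\Theta(n^{1-\varepsilon})$.

To bound the expansion, put $A=2C_1/b$ and let $r$ be large.

* If $\ell\le Ar/\log r$, then Lemma 7(3) gives $\nabla_r(G_\ell)=O(\ell^b)=O((r/\log r)^b)$.
* If $\ell>Ar/\log r$, then Lemma 7(4) gives $\nabla_r(G_\ell)=O(r^{b/2})=O((r/\log r)^b)$.

So $\mathcal G_0$ has the required properties.

Next we add subdivided cliques, as in [5]. Let $J_\ell$ be the clique on $\lceil g(\ell)\rceil$ vertices with each edge subdivided $\ell$ times. Let $\mathcal K$ consist of all subgraphs of the graphs $J_\ell$, for $\ell\ge1$.

A connected subgraph of $J_\ell$ with at most $t$ vertices contains at most $\min\{\lceil g(\ell)\rceil,1+t/\ell\}$ original vertices of the clique. This is $O(t^{1-\varepsilon})$: use the first term if $\ell\le t^\varepsilon$ and the second otherwise. Deleting the original vertices leaves a union of paths, and one further deletion gives a balanced separator. Applying this to the largest component shows that $s_{\mathcal K}(t)=O(t^{1-\varepsilon})$.

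The graph $J_r$ shows that $\nabla_{\mathcal K}(r)\ge(g(r)-1)/2$. For the reverse inequality there are two cases.

* If $\ell\le4r$, every minor of $J_\ell$ has treewidth, and hence density, at most $\lceil g(4r)\rceil=O(g(r))$.
* If $\ell>4r$, no two branch sets of radius at most $r$ that contain original vertices are adjacent. All other branch sets have degree at most $2$ in the minor. So $\nabla_r(J_\ell)\le2$.

Thus $\mathcal G=\mathcal G_0\cup\mathcal K$ has $s_{\mathcal G}(n)=\Theta(n^{1-\varepsilon})$ and $\nabla_{\mathcal G}(r)=\Theta(g(r))$. ∎

**Proof of Corollary 3.** For the upper bound, apply (4), which holds for every class, with $r=\lceil(\sqrt n\log n)^{1/(\beta+1)}\rceil$.

For tightness, take all subgraphs of the graphs $G_{m,\ell}$ with $\ell$ large and $m=2\lceil(\ell\log\ell)^{2\beta}\rceil$. Splitting at $\ell=(2C_1/\beta)r/\log r$ as above gives $\nabla_{\mathcal G}(r)=O(r^\beta)$. The graph $G_{m,\ell}$ has $n=\Theta(\ell^{2\beta+2}(\log\ell)^{2\beta})$ vertices, so
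$$s(G_{m,\ell})=\Omega(n/\ell)=\Omega\big(n^{1-\frac1{2\beta+2}}(\log n)^{\frac\beta{\beta+1}}\big).$$
Consecutive values of $n$ have bounded ratio, so this lower bound on $s_{\mathcal G}(n)$ holds for all large $n$. ∎

## Appendix: proof of Lemma 4, following [3, 11]

Let $n=|H|$, and let $f:V(H)\to\mathbb R$ be $1$-Lipschitz with median $0$. For each integer $j\ge0$, the set $\{f>j\}$ contains $\{f>j+1\}$ and its neighbourhood. The same holds for $-f$. Expansion therefore gives $|\{|f|>j\}|\le n(1+1/L)^{-j}$, and so $\|f\|_2=O(L\sqrt n)$.

By Kantorovich–Rubinstein duality, the least expected distance in a coupling of two probability vectors $\mu,\nu$ on $V(H)$ equals the maximum of $\langle f,\mu-\nu\rangle$ over $1$-Lipschitz $f$. By Cauchy–Schwarz, it is $O(L\sqrt n\,\|\mu-\nu\|_2)$.

Let $\mu_i$ be uniform on $A_i$. For nonempty $I\subseteq\{1,\dots,p\}$, let $\mu_I$ be the average of the $\mu_i$ with $i\in I$. We construct random pairs $(I_t,v_t)$, for $1\le t\le p$, such that $I_t$ is a uniform $t$-subset and, given $I_t$, the vertex $v_t$ has law $\mu_{I_t}$.

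Choose $(I_1,v_1)$ with this law. Given $(I_t,v_t)$, draw $v_{t+1}$ using an optimal coupling of $\mu_{I_t}$ and $\mu_{I_t^c}$. Then choose $i\notin I_t$ with probability proportional to $\mu_i(v_{t+1})$, and put $I_{t+1}=I_t\cup\{i\}$. Given $I_t$, the index $i$ is uniform in $I_t^c$, and given also $i$, the vertex $v_{t+1}$ has law $\mu_i$. So the invariant is preserved, and $\{v_1,\dots,v_p\}$ meets every $A_i$.

For $t<p$, write $\mu_{I_t}-\mu_{I_t^c}=\sum_ic_i\mu_i$, where $c_i=1/t$ for $i\in I_t$ and $c_i=-1/(p-t)$ otherwise. Then $\mathbb E\,c_i^2=1/(t(p-t))$. By symmetry and $\sum_ic_i=0$, we have $\mathbb E\,c_ic_j\le0$ for $i\ne j$. Also $\langle\mu_i,\mu_j\rangle\ge0$ and $\|\mu_i\|_2^2\le p/n$. Hence
$$\mathbb E\,\|\mu_{I_t}-\mu_{I_t^c}\|_2^2\le\frac{p^2}{n\,t(p-t)}.$$
Joining consecutive vertices $v_t$ by shortest paths gives a walk of expected length
$$O(pL)\sum_{t=1}^{p-1}\frac1{\sqrt{t(p-t)}}=O(pL).\qquad∎$$
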